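\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\tilde{\mathbb E}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\sos}{\mathsf{sos}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\mult}{mult}

\title{The Degree-$d$ SOS Program for Planted Clique\\ Has Value $d^{\Theta(1)}\,2^{-5d/8}\sqrt n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every fixed even $d$, the degree-$d$ Sum-of-Squares relaxation of maximum clique on $G(n,\frac12)$ has value between $c\,d^{1/2}2^{-5d/8}\sqrt n$ and $C\,d^{13/8}2^{-5d/8}\sqrt n$ with high probability, where $c$ and $C$ are absolute constants. At degree $4$ the value is at least $\sqrt n/21$.

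Raghavendra and Schramm, and independently Hopkins, Kothari and Potechin, proved a lower bound of $\tilde\Omega(\sqrt n)$ at degree $4$. Xu et al.\ removed the logarithms at that degree, and Barak et al.\ proved $n^{1/2-o(1)}$ at higher degrees. Our witness restricts pseudo-calibration to graphs of branchwidth at most $d$ and then adds a correction of vanishing mass. Our upper bound applies the Cauchy--Schwarz inequality about $\log_2 d$ times.
\end{abstract}

\section{Introduction}

Finding a largest clique is NP-hard, and the problem appears to stay hard on random inputs. The graph $G(n,\frac12)$ has clique number $(2+o(1))\log_2 n$, yet no known polynomial-time algorithm certifies a bound of $o(\sqrt n)$. The same barrier appears in the \emph{planted clique problem} \cite{Jer}, which asks whether a $k$-clique has been added to such a graph. Alon, Krivelevich and Sudakov \cite{AKS} solve it for $k=\varepsilon\sqrt n$ in time $n^{O(\log(1/\varepsilon))}$. A larger polynomial running time therefore buys a smaller constant, and one would like to know the rate of exchange.

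For the Lov\'asz--Schrijver hierarchy the rate is known: Feige and Krauthgamer \cite{FK} showed that the value after $r$ rounds has order $\sqrt{n/2^r}$. Their conditioning argument also bounds the stronger degree-$d$ Sum-of-Squares (SOS) relaxation by $O(2^{-d/4}\sqrt n)$.

Lower bounds for SOS came later. Following \cite{MPW,DM}, Raghavendra and Schramm \cite{RS} and Hopkins, Kothari and Potechin \cite{HKP} proved that the degree-$4$ value is at least $\sqrt n/\mathrm{polylog}\,n$. Barak, Hopkins, Kelner, Kothari, Moitra and Potechin \cite{BHK} proved $n^{1/2-O(\sqrt{d/\log n})}$ at degree $d$; see also Pang \cite{Pang}. Recently Xu, Fu, Qiao and Tao \cite{XFQT} reached $\Omega(\sqrt n)$ at degree $4$, and Potechin and Xu \cite{PX} showed that the degree-$2$ value is $(1+o(1))\sqrt n$.

These works leave open how the coefficient of $\sqrt n$ behaves as the degree increases. We determine it up to a factor polynomial in $d$.

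\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that for every fixed even $d\ge2$, with probability $1-n^{-\omega(1)}$, the degree-$d$ SOS value of $G\sim G(n,\frac12)$ lies between
\[
c\,d^{1/2}\,2^{-5d/8}\sqrt n\qquad\text{and}\qquad C\,d^{13/8}\,2^{-5d/8}\sqrt n .
\]
For $d=4$ it is at least $\sqrt n/21$.
\end{theorem}

Thus the least degree that certifies the bound $\varepsilon\sqrt n$ is $\frac85\log_2\frac1\varepsilon+\Theta(\log\log\frac1\varepsilon)$. Conditioning uses degree about $4\log_2\frac1\varepsilon$. We do not determine the exact power of $d$, and our proofs take $d$ fixed as $n\to\infty$.

We build on pseudo-calibration and the factorization at minimum vertex separators, both from \cite{BHK}. Discarding components without a root comes from \cite{JPRTX}, and repairing an infeasible witness is the strategy of \cite{RS,HKP}. Our norm estimates are $\ell_2$ versions of the separator bounds of \cite{AMP}, proved in the spirit of Haagerup's inequality \cite{Haa}. The upper bound iterates a squaring argument related to Kelner's example (see \cite{HKP}). Growth constants of bounded-treewidth graphs appear as thresholds for planted clique \emph{algorithms} in work of Kunisky and Mao \cite{KM}, and branchwidth is known to govern the evaluation of graph sums by matrix products \cite{AKK}.

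\subsection{Notation}
Throughout, $d=2r$ is fixed. The constants $c,C$ are absolute, while asymptotic notation may depend on all fixed parameters unless we say otherwise. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-\xi})$ for every fixed $\xi$. A bound $n^{a+o(1)}$ holds w.o.p.\ if $n^{a+\delta}$ does for every fixed $\delta>0$.

A graph $H$ is a set of pairs from $[n]$, and $V(H)$ is the set of their endpoints. We put $\chi_e=1$ if $e\in G$ and $\chi_e=-1$ otherwise, and $\chi_H=\prod_{e\in H}\chi_e$. The symbols $\|\cdot\|$ and $\|\cdot\|_F$ denote the spectral and Frobenius norms.

\subsection{Organization}
Section~\ref{sec:overview} describes the relaxation, the witness and the tools. Section~\ref{sec:main} proves that the corrected witness is feasible and proves the upper bound. Section~\ref{sec:conc} contains the random matrix estimates. Appendix~\ref{app} proves two facts about branchwidth.

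\section{Preliminaries and Proof Overview}\label{sec:overview}

\subsection{The Degree-$d$ Relaxation}
For $\mu:\binom{[n]}{\le d}\to\mathbb R$, let $M_\mu(I,J)=\mu(I\cup J)$ for $|I|,|J|\le r$. Define
\[
\sos_d(G)=\max\Big\{\sum_i\mu(\{i\})\ :\ \mu(\emptyset)=1,\ \ \mu(S)=0\text{ unless $S$ is a clique},\ \ M_\mu\succeq0\Big\}.
\]
Let $\sos_d^+(G)\le\sos_d(G)$ be the value with the extra constraints $0\le\mu\le1$. The program of \cite{RS} is $\sos_4^+$. Our bounds hold for both versions.

Given a graph $H$, a set $S$ of \emph{roots} and $F\subseteq H$, put $\partial F=V(F)\cap(S\cup V(H\setminus F))$. The pair $(H,S)$ has \emph{width at most $d$} if $H$ can be split in two recursively, down to single edges, so that every part $F$ has $|\partial F|\le d$. For $S=\emptyset$ this is branchwidth \cite{GMX}. Let $b_d(m)$ be the number of graphs on $[m]$ of branchwidth at most $d$, and let
\[
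\gamma_d=\limsup_{m\to\infty}\,(b_d(m)/m!)^{1/m}.
\]

\begin{theorem}[Formal version of Theorem~\ref{thm:main}]\label{thm:formal}
Fix an even $d\ge2$.
\begin{enumerate}
\item[(a)] For every $0<\lambda<\gamma_d^{-1/2}$, w.o.p.\ $\sos_d^+(G)\ge(\lambda-o(1))\sqrt n$.
\item[(b)] W.o.p.\ $\sos_d(G)\le C\,d^{13/8}2^{-5d/8}\sqrt n$.
\item[(c)] We have $\gamma_d\le C\,2^{5d/4}/d$ and $\gamma_4<21^2$.
\end{enumerate}
\end{theorem}

The exponent comes from gluing cliques of size $3d/2$ along sets of size $d$, which gives about $5d/4$ edges per vertex. From now on we fix $\lambda<\gamma_d^{-1/2}$ and put $p=\lambda/\sqrt n$. We also fix $\zeta>1$ with $\zeta\lambda<\gamma_d^{-1/2}$, so that all our estimates hold with $\zeta p$ in place of $p$.

\subsection{The Narrow Witness}
A \emph{ribbon} $\rho=(I,J,H)$ is a graph $H$ with left and right root sets of size at most $d$. Its vertex set is $V(\rho)=I\cup J\cup V(H)$, and $\chi_\rho=\chi_H$. A \emph{separator} is a vertex set meeting every $I$--$J$ path, including one-vertex paths. A ribbon $(I,X,H)$ is
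\begin{itemize}
\item \emph{linked} if it has $|X|$ vertex-disjoint $I$--$X$ paths;
\item \emph{middle} if it is linked and $|I|=|X|$;
\item \emph{left} if $X$ is its unique minimum separator, no edge lies inside $X$, and every vertex outside $X$ can be reached from $I$ without meeting $X$.
\end{itemize}
Left ribbons are linked, by Menger's theorem. Cutting at the minimum separators closest to $I$ and to $J$ gives the \emph{canonical factorization}.

\begin{fact}[\cite{BHK}]\label{fact:canon}
Every ribbon $(I,J,H)$ is, in exactly one way, the union of a left ribbon $\sigma=(I,X,\cdot)$, a middle ribbon $\tau=(X,X',\cdot)$ and a left ribbon $\sigma'=(J,X',\cdot)$ such that $V(\sigma)\setminus X$, $V(\tau)$ and $V(\sigma')\setminus X'$ are pairwise disjoint.
\end{fact}

Pseudo-calibration sums $p^{|S\cup V(H)|}\chi_H$ over all small graphs $H$. For constant $\lambda$, the $2^{\binom m2}$ graphs on $m$ vertices make the variance grow too quickly, so we keep fewer graphs. Call $(H,S)$ \emph{narrow} if $|S|\le d$, its width is at most $d$, and every component of $H$ meets $S$. A ribbon is narrow if $(H,I\cup J)$ is.

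\begin{definition}[Narrow witness]
Let $T=\lceil K_0\log n\rceil$ for a large constant $K_0$, and put
\[
\mu(S)=\sum_{(H,S)\text{ narrow},\ |S\cup V(H)|\le T}p^{|S\cup V(H)|}\chi_H .
\]
\end{definition}

\begin{lemma}\label{lem:narrow}
Edges inside $S$ do not affect whether $(H,S)$ is narrow. Moreover, let $(I,X,H_1)$ and $(J,X,H_2)$ be edge-disjoint linked ribbons whose only common vertices are those of $X$, with $|I\cup J|,|I\cup X|,|J\cup X|\le d$. Then $(I,J,H_1\cup H_2)$ is narrow if and only if both ribbons are.
\end{lemma}
\begin{proof}
Deleting edges does not increase width, and an edge inside $S$ can be split off first. This proves the first claim. In the second claim, the condition on components transfers in both directions because every vertex of $X$ is joined to $I$. If both ribbons are narrow, split the union into $H_1$ and $H_2$ and continue with their decompositions. No boundary grows.

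Conversely, intersect each part $F$ of a decomposition of the union with $H_2$. A boundary vertex of $F\cap H_2$ outside $X$ lies in $\partial F$. For $x\in X\cap V(F)$, follow the path in $H_1$ from $x$ to $I$. Its last vertex in $V(F)$ lies in $\partial F$. All these vertices of $\partial F$ are distinct, so the new boundary has size at most $d$. The case of $H_1$ is symmetric.
\end{proof}

By the first claim, $\mu(S)$ has the factor $\prod_{e\subseteq S}(1+\chi_e)$ and so vanishes off cliques. Also $\mu(\emptyset)=1$. The second claim suggests that $M_\mu\approx LQL^\top$, where
\[
L(I,X)=\sum_{\sigma}p^{|V(\sigma)|-|X|}\chi_\sigma,\qquad Q(X,X')=\sum_\tau p^{|V(\tau)|}\chi_\tau .
\]
Here the indices have size at most $r$. The sums run over narrow left ribbons and narrow middle ribbons, respectively, with the given roots and at most $T$ vertices.

\subsection{The Problematic Terms}
The product $LQL^\top$ also contains triples of ribbons that overlap. We use the following language for such terms.

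A \emph{configuration} $\cC$ consists of root sets $I,J$, boundedly many marked vertices, and boundedly many graphs $H_1,\dots,H_K$ of branchwidth at most $d$. The graphs may overlap, and they have $O(\log n)$ vertices in all. The configuration carries an integer $\deg\cC=\sum_i|V(H_i)|+O(1)$. Its \emph{visible ribbon} is $\cC^\circ=(I,J,H_1\triangle\cdots\triangle H_K)$, and it contributes $p^{\deg\cC}\chi_{\cC^\circ}$ to the entry $(I,J)$ of a matrix.

A vertex of $\cC$ is \emph{present} if it belongs to $V(\cC^\circ)$, and \emph{absent} otherwise. The \emph{excess} is
\[
g(\cC)=\deg\cC-\#\{\text{present vertices}\}-2\,\#\{\text{absent vertices}\}.
\]
A narrow ribbon $\rho$ is a configuration of degree $|V(\rho)|$ and excess $0$. If $\cC_1$ has roots $(I,X)$ and $\cC_2$ has roots $(X,J)$, their \emph{product} has roots $(I,J)$, all the graphs and marks of both, marks on $X$, and degree $\deg\cC_1+\deg\cC_2-|X|$.

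\begin{lemma}\label{lem:overlap}
Let $\sigma=\cC_1^\circ$ and $\rho=\cC_2^\circ$, and suppose that $\sigma$ is linked. Let $A$ be the set of vertices of $X$ that are absent in $\cC_1\cC_2$. Let $P$ be the set of vertices of $(V(\sigma)\cap V(\rho))\setminus X$ that are present in it. Then
\begin{equation}\label{eq:excess}
g(\cC_1\cC_2)=g(\cC_1)+g(\cC_2)+(|P|-|A|)+2N,
\end{equation}
where $N$ counts the vertices that belong to both factors and are absent in at least one. There are disjoint paths, contained in both $\sigma$ and $\rho$, that lead from each $x\in A$ through absent vertices to a vertex of $P$. In particular $|P|\ge|A|$. If $\sigma$ is left and $|P|=|A|$, then $V(\sigma)\cap V(\rho)=X$.
\end{lemma}
\begin{proof}
A vertex that lies in only one of $\sigma,\rho$ stays present, and \eqref{eq:excess} follows by counting vertices. From $x\in A$, follow its path in $\sigma$ towards $I$ until the first present vertex. Each edge used has an absent endpoint, so it also lies in $\rho$. The path therefore stops in $P$.

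For the same reason, on any path of $\sigma$ from $I$ to an absent vertex, the vertex before the first absent one lies in $P\cup(X\setminus A)$. Hence this set is a separator of $\sigma$. If $\sigma$ is left and $|P|=|A|$, it equals $X$, so $A=P=\emptyset$. Every vertex of $\sigma$ outside $X$ is reachable from $I$ avoiding $X$, so none is absent. Thus none lies in $\rho$.
\end{proof}

Overlapping triples therefore have positive excess. In \cite{BHK} such terms are factored again. We cannot do that, because Lemma~\ref{lem:narrow} applies only at minimum separators. We will instead dominate a whole class of matrices, described by a small amount of data.

View a configuration as a relational structure on its vertices and edges. Its \emph{$q$-type} is the set of monadic second-order (MSO) sentences of quantifier rank at most $q$ that it satisfies. There are finitely many $q$-types. If two edge-disjoint structures share only marked vertices, their $q$-types determine the $q$-type of their union; this is the Feferman--Vaught theorem \cite{Mak,CE}.

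The \emph{$q$-census} records, for each $q$-type, the number of ways to obtain it by marking a further $q$-tuple of vertices. On $O(\log n)$ vertices it takes $(\log n)^{O(1)}$ values, and it determines the number of vertices. Splitting a tuple between two sides shows that censuses, like types, determine the census of a union. The census of a substructure formed by some of the $H_i$ is determined by a higher census of the whole.

A family of configurations is \emph{definable} if membership and degree are functions of the $q$-census for a fixed $q$. These functions may depend on $n$. Narrowness and branchwidth at most $d$ are MSO properties (Appendix~\ref{app}). Our other conditions concern sizes, paths, vertex sets and boundedly many named vertices. Hence all the families used below are definable.

\begin{definition}[Tame matrices]
Fix $K$ and $q$. A \emph{thin colouring} of $H$ is a partition of its edges into $K$ graphs of branchwidth at most $d$, with at most $K$ vertices lying in more than one. Let $\mult(H)$ be the number of thin colourings. A \emph{basic} matrix is the sum of the contributions $p^{|V(\rho)|}\chi_\rho$ over one $q$-census class of thinly coloured ribbons with at most $K\log n$ vertices. A matrix is \emph{tame} if, for some fixed $K$ and $q$, it is a combination of basic matrices with coefficients of size $(\log n)^{O(1)}$.
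\end{definition}

\subsection{Norm Estimates}
A matrix $F$ depending on $G$ acts by multiplication on vector-valued functions of $G$. The functions $\chi_\alpha e_I$ form an orthonormal basis, indexed by \emph{states} $a=(I,\alpha)$. Put $V(a)=I\cup V(\alpha)$. For states $a=(I,\alpha)$ and $b=(J,\beta)$, write
\[
Y=V(a)\setminus V(b),\qquad Y'=V(b)\setminus V(a).
\]
The $(a,b)$ entry of the multiplication operator is the coefficient in $F$ of the ribbon $\rho=(I,J,\alpha\triangle\beta)$. We have $V(\rho)=Y\cup X\cup Y'$, where $X=V(\rho)\cap V(a)\cap V(b)$ is the \emph{pinned set}. No edge of $\rho$ joins $Y$ to $Y'$, so $X$ is a separator.

On states with at most $K\log n$ vertices, define
\[
\cK_s(a,b)=\sum p^{|Y|+|X|+|Y'|}\mult(H_L)\mult(H_R).
\]
The sum is over sets $X\subseteq V(a)\cap V(b)$ with $|X|\ge s$, and graphs $H_L$ on $Y\cup X$ and $H_R$ on $X\cup Y'$ with $H_L\triangle H_R=\alpha\triangle\beta$. The next three lemmas are proved in Section~\ref{sec:conc}. Their bounds are uniform once the parameters such as $K$ and $q$ are fixed.

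\begin{lemma}\label{lem:kernel}
For fixed $K$ and $s$, we have $\|\cK_s\|\le p^sn^{o(1)}$.
\end{lemma}

\begin{lemma}\label{lem:norm}
Suppose that every ribbon $\rho=(I,J,H)$ occurring in $F$ has $O(\log n)$ vertices, has $s$ disjoint $I$--$J$ paths, and has a coefficient of absolute value at most $(\log n)^{O(1)}\mult(H)\,p^{|V(\rho)|}$. Then w.o.p.\ $\|F\|\le p^sn^{o(1)}$.
\end{lemma}

\begin{lemma}\label{lem:fold}
Given a definable family of configurations, let $F_g$ be the sum of its members of excess $g$. For each fixed $g\ge0$, the matrix $n^{g/2}F_g$ is tame, and it uses only the visible ribbons of those members. Moreover, w.o.p.\ $\|\sum_{g'\ge g}F_{g'}\|\le n^{-g/2+o(1)}$.
\end{lemma}

\subsection{The Corrected Witness}
Call $\nu:\binom{[n]}{\le d}\to\mathbb R_{\ge0}$ \emph{positive} if it vanishes off cliques and $M_\nu\succeq0$. For $F$ indexed by sets of size at most $r$, let
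\[
\cost(F)=\inf\big\{\nu(\emptyset):\ \nu\text{ positive},\ |v^\top Fv|\le v^\top M_\nu v\text{ for all $v$ supported on cliques}\big\}.
\]
This is a seminorm. If $\nu$ is the sum of the point masses at all cliques of size at most $r$, then $\nu(\emptyset)=O(n^r)$, and M\"obius inversion gives $\|v\|^2\le O(n^r)\,v^\top M_\nu v$. Hence
\begin{equation}\label{eq:trivial}
\cost(F)\le O(n^d)\,\|F\| .
\end{equation}

We will prove that $Q\succeq0$ and that tame matrices cost at most $n^{1/4+o(1)}$. The overlap terms carry a factor $n^{-1/2}$, so they are dominated by a positive $\nu$ with $\nu(\emptyset)=o(1)$. Our witness is $(\mu+\nu)/(1+\nu(\emptyset))$.

\section{Proof of the Main Result}\label{sec:main}

\subsection{Proving that $Q\succeq0$}
Components hanging from a separator put true logarithmic factors into the norms of the individual terms of $Q$ \cite{XFQT}. We avoid them by showing that $Q$ never becomes singular as $p$ increases from zero.

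\begin{theorem}\label{thm:Q}
For every $\xi$, if $K_0$ is large enough, then with probability $1-O(n^{-\xi})$ we have $Q\succeq0$ and $\mu(S)\ge0$ for all $S$.
\end{theorem}
\begin{proof}
Let $\cI$ be either the family of all $s$-sets with $s\le r$, or a single set $S$ of size $s\le d$. Summing over all narrow middle ribbons with both root sets in $\cI$, put
\[
Q(z)=2^{-\binom s2}\sum_\tau(zp)^{|V(\tau)|-s}\chi_\tau=\sum_kz^kQ_k .
\]
Then $Q_0=\Pi$ is the projection onto the cliques in $\cI$, and $Q_k=\Pi Q_k\Pi$. The matrix $\sum_{k\le T-s}Q_k$ is a positive multiple of a block of $Q$ in the first case, and of $\mu(S)$ in the second. By a union bound, it suffices to show that it is positive semidefinite with probability $1-O(n^{-\xi})$ for arbitrary $\xi$.

Let $\cH$ be the span of the states with root set in $\cI$ and at most $T$ vertices. The operator $\Pi$ averages over the edges inside the root set, so it preserves $\cH$. Let $\mathbf Q(z)$ be the compression to $\cH$ of multiplication by $Q(z)$. We first show that for complex $|z|\le\zeta$, both $\mathbf Q(z)$ and its inverse on $\Pi\cH$ have norm at most $n^{o(1)}$.

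\paragraph{An approximate square root.}
For a state $a=(I,\alpha)$ and $Z\subseteq V(a)$, let $\alpha_Z$ be the set of edges meeting $Z$. Put
\[
I_Z=(I\cup V(\alpha_Z))\setminus Z,\qquad a-Z=(I_Z,\alpha\setminus\alpha_Z),
\]
so that $V(a-Z)=V(a)\setminus Z$. Write $a-Z\preceq a$ if $I_Z\in\cI$ and $(I,I_Z,\alpha_Z)$ is a narrow middle ribbon. By Lemma~\ref{lem:narrow} this is a partial order.

Suppose $a-Z\preceq a$. For $Z_1\subseteq Z$, the set $I_{Z_1}$ is a separator of $(I,I_Z,\alpha_Z)$, so $|I_{Z_1}|\ge s$. By Lemma~\ref{lem:narrow}, the state $a-Z_1$ lies between $a-Z$ and $a$ exactly when $|I_{Z_1}|=s$. The function $Z_1\mapsto|I_{Z_1}|=|I\cup Z_1\cup V(\alpha_{Z_1})|-|Z_1|$ is submodular, so its minimizers are closed under union and intersection. Every interval of the order is thus a distributive lattice, and the M\"obius function takes values in $\{0,\pm1\}$ \cite[Example 3.9.6]{Sta}.

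Define $R$ on $\cH$ by $R(a,a-Z)=(zp)^{|Z|}$ for $a-Z\preceq a$, with all other entries zero. The entries of $R^{-1}$ are those of $R$ times the M\"obius function. Both matrices are dominated entrywise by $(\zeta p)^{-s}\cK_s$, taken with parameter $\zeta p$, so both have norm at most $n^{o(1)}$.

Changing an edge inside $I$ does not affect whether $a-Z\preceq a$, and it changes $a-Z$ only inside $I_Z$. Hence $R$ preserves $\Pi\cH$. It follows that $R\Pi R^\top$ and its inverse on $\Pi\cH$ have norm at most $n^{o(1)}$.

A term of $(R\Pi R^\top)(a,b)$ is a pair $a-Z\preceq a$, $b-Z'\preceq b$ of states that have the same root set $X$ and differ only inside $X$. If $Z\cap Z'=\emptyset$, then $Z=Y$ and $Z'=Y'$. By Lemma~\ref{lem:narrow}, the term is then the entry $\mathbf Q(z)(a,b)$, whose pinned set is $X$. Conversely, suppose that a nonzero entry has a pinned set $X$ of size $s$. The separators $I_Y$ and $J_{Y'}$ lie in $X$, so they equal $X$, and the entry arises in this way.

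The other entries of $\mathbf Q(z)$ have at least $s+1$ pinned vertices. A term with $Z\cap Z'\neq\emptyset$ is counted by $\cK_{s+1}$, using the set $X\cup(Z\cap Z')$, with multiplicity at most $T^s$. Lemma~\ref{lem:kernel} gives $\|\mathbf Q(z)-R\Pi R^\top\|\le n^{-1/2+o(1)}$. This proves the claimed bounds on $\mathbf Q(z)$ and its inverse.

\paragraph{Passing to a single graph.}
Let $\sum_kz^kP_k$ be the formal inverse of $Q(z)$ on the range of $\Pi$. Multiplication by $Q_k$ adds at most $k$ vertices to a state. So for $k\le T-s$, the $k$th Taylor coefficient of $\mathbf Q(z)^{-1}$ sends $\Pi e_I$ to the column $P_ke_I$. Cauchy's estimate gives
\[
\E\|P_k\|_F^2,\ \E\|Q_k\|_F^2\le n^{s+o(1)}\zeta^{-2k}\qquad(k\le T-s).
\]
By Markov's inequality, with probability $1-O(n^{-\xi})$ all these matrices have norm at most $n^{\xi+d}\zeta^{-k}$. For $z\in[0,1]$, the product of the two series truncated at degree $T-s$ then differs from $\Pi$ by at most $T^2n^{2\xi+2d}\zeta^{s-T}$ in norm. This is less than $1$ for large $K_0$.

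Hence the symmetric matrix $\sum_{k\le T-s}z^kQ_k$ is nonsingular on the range of $\Pi$ for all $z\in[0,1]$. It is positive definite there at $z=0$, and so also at $z=1$.
\end{proof}

\subsection{Covers and Skeletons}
To dominate a tame matrix, we cut its ribbons into boundedly many well-connected pieces and treat each piece as a hyperedge. This subsection shows that the canonical factorization survives, up to simpler terms.

A \emph{cover} of a ribbon $\rho=(I,J,H)$ consists of a set $U$ with $I\cup J\subseteq U\subseteq V(\rho)$, a list of \emph{links} $t_e\subseteq U$, and an assignment of each component of $H-U$ to a link containing all its neighbours. The \emph{piece} $B_e$ consists of the edges meeting the components assigned to $e$. Its \emph{boundary} is $t_e$ and its \emph{interior} is $V(B_e)\setminus t_e$. Edges inside $U$ are \emph{plain}.

The \emph{weight} of the cover is $|U|+\sum_e4^{|t_e|}$, and the \emph{complexity} $\kappa(\rho)$ is the minimum weight of a cover. If $|I\cup J|\le d$, then a single link gives
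\[
\kappa(\rho)\le D:=d+4^d .
\]
A piece is \emph{solid} if it is nonempty, every boundary vertex lies on one of its edges, and any two disjoint boundary sets $A,A'$ of equal size are joined in it by $|A|$ disjoint paths avoiding the rest of the boundary.

For links $e<e'$, a nonempty vertex set $Z$ is \emph{movable from $e'$ to $e$} if:
\begin{itemize}
\item each vertex of $Z$ is interior to $B_{e'}$, or is a non-root lying in $t_e$ and $t_{e'}$ and in no other link or plain edge;
\item each neighbour of $Z$ in $B_{e'}$ is interior to $B_{e'}$ or lies in $t_e\cap t_{e'}$;
\item exactly $|Z\cap U|$ of these neighbours are interior vertices outside $Z$.
\end{itemize}
A cover is \emph{rigid} if it has no movable set. In a rigid cover, each component is assigned to the first link that contains its neighbours.

\begin{lemma}\label{lem:cover}
All pieces of a minimum cover are solid. Every ribbon has a rigid minimum cover.
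\end{lemma}
\begin{proof}
An empty piece or an unused boundary vertex can be dropped. If $A,A'\subseteq t_e$ are not joined as required, Menger's theorem gives a separating set $W$ with $|W|<|A|$. Add $W$ to $U$, and replace $t_e$ by $(t_e\setminus A)\cup W$ and $(t_e\setminus A')\cup W$. With $m=|t_e|$, the weight changes by at most $m/2+2\cdot4^{m-1}-4^m<0$.

Now choose a minimum cover whose sequence of interior sizes is lexicographically largest. Suppose that $Z$ is movable from $e'$ to $e$. In $U$, $t_e$ and $t_{e'}$, replace $Z\cap U$ by the neighbours of $Z$ that are interior to $B_{e'}$ and outside $Z$. Add $Z$ to the interior of $B_e$. The result is a cover of the same weight with a larger sequence, a contradiction.
\end{proof}

A \emph{kind} is a census class of thinly coloured solid pieces with ordered boundary and $O(\log n)$ vertices. A \emph{skeleton} $\Sigma$ consists of a set $U\subseteq[n]$, root sets $I,J\subseteq U$, plain edges on $U$, and a set of links. Each link is now a tuple $t_e$ of distinct vertices together with a kind. Every non-root must lie in a plain edge or a link. The weight $|\Sigma|$ is $|U|+\sum_e4^{|t_e|}$, and it will always be bounded.

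The \emph{graph of $\Sigma$} has the plain edges and a clique on each link. Apply Fact~\ref{fact:canon} to this graph. Give a plain edge or link to an outer part if it meets a vertex of that part outside the separator, and give everything else to the middle part. This factors $\Sigma$ uniquely into a \emph{left}, a \emph{middle} and another left skeleton.

A \emph{realization} of $\Sigma$ chooses for each link a piece $B_e$ of its kind, with boundary $t_e$ and with interior disjoint from $U$. The interiors may overlap each other. Together with the plain edges and marks on $U$, this is a configuration. Its degree is $|U|$ plus the sum of the sizes of the interiors.

Unlike left ribbons, two pieces can overlap without creating excess, as in the backtracking intersections of \cite{PX}. We include these overlaps in the definition.

\begin{definition}\label{def:folded}
A realization is \emph{folded} if no vertex lies in three interiors, and there are disjoint paths that match the absent vertices $x\in U$ bijectively to the present vertices $\pi(x)$ lying in two interiors, in the following way. Each such $x$ lies in exactly two links $e,e'$. Its path lies in $B_e\cap B_{e'}$, and all vertices of the path other than $x$ are interior to both pieces.
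\end{definition}

A folded realization has excess $0$. Indeed, an absent vertex of $U$ contributes $-1$, a present vertex in two interiors contributes $1$, and all other vertices contribute $0$.

Put $\pi(u)=u$ for present $u\in U$. The visible ribbon has a cover with vertex set $\pi(U)$ and links $\pi(t_e)$, in which the interior of the $e$th piece consists of the vertices interior to $B_e$ alone. This cover has weight $|\Sigma|$. We call the realization \emph{sound} if all its pieces are solid. In particular, a realization with disjoint interiors is sound.

The visible ribbon of a sound realization has at least as many disjoint $I$--$J$ paths as the graph of $\Sigma$. To see this, take chordless paths in that graph, so that each makes at most one step in each link. Then replace the steps in each link by disjoint paths through the solid piece, from the set of their tails to the set of their heads.

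Call a configuration \emph{$w$-negligible} if it has positive excess, or if it has excess $0$ and its visible ribbon has complexity less than $w$.

\begin{lemma}\label{lem:factor}
\begin{enumerate}
\item[(a)] A sound realization restricts to sound realizations of the three canonical parts of its skeleton.
\item[(b)] Let $\Sigma_1,\Sigma_0,\Sigma_2$ be left, middle and left skeletons with matching separators of size $s$, otherwise placed arbitrarily. Put $w=|\Sigma_1|+|\Sigma_0|+|\Sigma_2|-2s$. A product of sound realizations of them is either $w$-negligible, or a sound realization of a skeleton with these canonical parts.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $x$ be an absent vertex of one of the two separators. It is not a root, and it has no plain edge, since plain edges never cancel. It lies on one of the $s$ disjoint paths in the graph of the skeleton, so its two links belong to different parts. Conversely, links in different parts meet only in the separators.

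Restricting to a part therefore drops exactly the paths of Definition~\ref{def:folded} that belong to links in different parts. What remains is folded. Each piece of its cover contains the corresponding solid piece of the whole, together with the dropped paths in that piece. Extending along these paths shows that it is solid.

(b) We multiply the middle factor by the outer factors one at a time. So let $\cC_1$ be a sound realization of a left skeleton of weight $w_1$ with right roots $X$. Let $\cC_2$ be either $w_2$-negligible or a sound realization of a skeleton of weight $w_2$. Put $w=w_1+w_2-|X|$, and assume that $\cC_1\cC_2$ is not $w$-negligible. We show that it is a sound realization of two skeletons that share only $X$.

The ribbon $\cC_1^\circ$ is linked, so all four terms in \eqref{eq:excess} are nonnegative, and hence zero. The paths of Lemma~\ref{lem:overlap} thus match $A$ with $P$. Let $\phi$ send each vertex of such a path to its end in $P$, and fix all other present vertices. Leave $\phi$ undefined elsewhere.

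Take a cover of $\cC_i^\circ$ with vertex set $U_i$: the cover described above if $\cC_i$ is sound, and a minimum cover otherwise. We claim that $U^*=\phi(U_1\cup U_2)$, with the links $\phi(t_e)$, covers the visible ribbon of the product. The set $U^*$ contains every present vertex common to the two ribbons. So each component left by deleting $U^*$ lies within a component $W$ of one old cover, assigned to a link $e$, say. Any of its neighbours lies in $t_e$ or in $W\cap P$. In the second case, the path from that neighbour back to $X$ leaves $W$ through $t_e$. In both cases the neighbour lies in $\phi(t_e)$, which proves the claim.

The new cover has weight at most $w$. By our assumption it has weight exactly $w$ and is a minimum cover. Hence $\cC_2$ is sound, $U_1\cap U_2=X$, and $\phi$ is defined and injective on $U_1\cup U_2$. A common vertex outside $X$ has either no image or the same image as a vertex of $A$, so it is not in $U_1\cup U_2$. Also $N=0$ in \eqref{eq:excess}. Thus the skeletons share only $X$, and every other common vertex is interior to exactly one piece on each side.

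The path of $x\in A$ now runs within a single piece on each side. If $x$ lay in a third link $f$, then $\phi(x)$ would be an unused boundary vertex of the new $f$th piece, contradicting Lemma~\ref{lem:cover}. So the old paths and the new ones show that the product is folded. Its cover is a minimum cover, so it is sound.
\end{proof}

\subsection{Bounding the Cost of Tame Matrices}

\begin{theorem}\label{thm:cost}
If $F$ is tame and indexed by sets of size at most $r$, then w.o.p.\ $\cost(F)\le n^{1/4+o(1)}$.
\end{theorem}

We prove this by showing that any worse exponent improves itself. For $0\le j\le D$, let $\omega_j$ be the infimum of the $a\ge0$ such that, for every fixed $K$ and $q$, w.o.p.\ all basic matrices whose ribbons have complexity at most $j$ cost at most $n^a$. By \eqref{eq:trivial} and Lemma~\ref{lem:norm}, $\omega_j\le d$. Put
\[
\epsilon=\frac1{4D},\qquad\theta=n^{-\epsilon},\qquad\omega'=\max_j\,(\omega_j-\epsilon j),\qquad\omega_*=\max\Big\{0,\ \omega_D-\frac12,\ \omega'-\epsilon\Big\}.
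\]
Call a matrix \emph{cheap} if w.o.p.\ it costs at most $n^{\omega_*+o(1)}$. Then
\begin{equation}\label{eq:cheap}
\theta^w\text{ times the sum of a definable family of $w$-negligible configurations is cheap.}
\end{equation}
Indeed, by Lemma~\ref{lem:fold} the terms of excess $0$ have exponent at most $\omega'-\epsilon$, and those of excess $1,\dots,2d$ have exponent at most $\omega_D-\frac12$. The remaining terms cost $o(1)$ by \eqref{eq:trivial}. All estimates below are uniform over the polylogarithmically many choices of kinds.

Let $\Sigma$ be a left skeleton with $s$ right roots. Define $L_\Sigma$, with rows indexed by sets and columns by $s$-tuples, by summing $p^{\deg\cC-s}\chi_{\cC^\circ}$ over all injective placements of $\Sigma$ in $[n]$ and all their sound realizations $\cC$.

\begin{lemma}\label{lem:left}
If $|\Sigma|\le D$, then $\theta^{2|\Sigma|-s}p^sL_\Sigma L_\Sigma^\top$ is cheap.
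\end{lemma}
\begin{proof}
We use induction on the size of the left root set $I_0$ of $\Sigma$. A \emph{labelled skeleton} is a skeleton with a map $\ell$ from its vertices to those of $\Sigma$ that carries each link to a link of $\Sigma$ of the same kind.

Choose a parameter $y\in[1,2]$ for each vertex and each link of $\Sigma$. Choose a parameter $z\in[0,\frac12]$ for each unordered pair of labels, possibly equal, except that $z=1$ when both labels lie in $I_0$. The coefficient of a labelled skeleton of weight $w$ is $\theta^w$ times the parameters of all its vertices, links and plain edges.

Let $\nu(S)$ be the sum, with these coefficients, of all sound realizations of labelled skeletons that have weight at most $D$, root set $S$, and $\ell(S)\subseteq I_0$. Plain edges inside $S$ are summed freely with $z=1$, so $\nu$ vanishes off cliques. For a clique $S$ that admits a labelling, the skeletons of weight $|S|$ contribute at least $(\theta p)^{|S|}$. The others contribute at most $\theta(\theta p)^{|S|}n^{o(1)}$ in absolute value, by Lemmas~\ref{lem:fold} and~\ref{lem:norm} with $I=J=S$. So w.o.p.\ $\nu\ge0$ and $\nu(\emptyset)=1+o(1)$.

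Form matrices $\hat L$ and $\hat Q$ in the same way from left and middle labelled skeletons of weight at most $D$. Their inner indices are arbitrarily labelled sets $(X,\ell)$, and the factors $\theta$, $y$ and $p$ of the vertices of $X$ go to $\hat Q$. A sound realization of weight $w>D$ is $w$-negligible. So by Lemma~\ref{lem:factor} and \eqref{eq:cheap}, the matrix $M_\nu-\hat L\hat Q\hat L^\top$ is cheap.

Call $(X,\ell)$ \emph{good} if its vertices with labels in $I_0$ form a clique. The rows and columns of $\hat Q$ at other indices vanish. In the block $|X|=k$, the skeletons of weight $k$ give the diagonal entries $(\theta p)^k\prod y\prod(1+z\chi)$, which are $\Omega((\theta p)^k)$ at good indices. The remaining skeletons give a matrix of norm at most $\theta(\theta p)^kn^{o(1)}$, again by Lemmas~\ref{lem:fold} and~\ref{lem:norm}. Adding to $\nu$ a functional that dominates the cheap error, we obtain a positive $\nu'$ with $\nu'(\emptyset)\le n^{\omega_*+o(1)}$ and
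\begin{equation}\label{eq:dom}
(\theta p)^s\sum_{(X,\ell)\text{ good},\ |X|=s}(\hat L^\top v)(X,\ell)^2\le O(1)\,v^\top M_{\nu'}v
\end{equation}
for all $v$ supported on cliques.

Keep only the columns labelled bijectively by the right roots of $\Sigma$. These correspond to $s$-tuples. Each $(\hat L^\top v)(X,\ell)$ is a polynomial of bounded degree in the parameters. By interpolation, each of its coefficients is a fixed combination of its values at boundedly many allowed points. After summing the corresponding functionals $\nu'$, inequality \eqref{eq:dom} therefore holds for any one coefficient.

Take the coefficient of the monomial of $\Sigma$ itself. The skeletons contributing to it are copies of $\Sigma$, except that their plain edges inside $I_0$ may differ and their left root set may be a proper subset of $I_0$. Those with fewer roots are controlled by induction. Since $v$ is supported on cliques, the others sum to a positive constant times $\theta^{|\Sigma|-s}L_\Sigma^\top v$. This vector vanishes at columns that are not good, and the lemma follows.
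\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
Let $F$ be basic. After raising $q$, we may assume that all its ribbons have the same complexity $j$. Divide each coloured ribbon equally among its rigid minimum covers, taken with an ordering of $U$. Such a cover is specified by boundedly many vertices, so the number of covers is a function of a higher census. That census is in turn determined by the skeleton, the colours of the plain edges and the censuses of the pieces.

Hence $F$ is a combination, with bounded coefficients, of polylogarithmically many matrices $F_\Sigma$. Here $\Sigma$ is a skeleton of weight $j$ whose kinds admit no movable set, and $F_\Sigma$ sums over its placements and their realizations with disjoint interiors.

These are all the sound realizations of $\Sigma$. Indeed, suppose that the interiors of $B_e$ and $B_{e'}$ meet in a folded realization, with $e<e'$. Let $Z$ be the set of absent vertices common to the two pieces, which is nonempty. Every edge of $B_{e'}$ at $Z$ also lies in $B_e$. The paths of Definition~\ref{def:folded} match $Z\cap U$ with the interior neighbours of $Z$ outside $Z$. So $Z$ is movable, a contradiction.

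Let $\Sigma_1,\Sigma_0,\Sigma_2$ be the canonical parts of $\Sigma$, with separators of size $s$. Let $Q_{\Sigma_0}$, indexed by $s$-tuples, sum the sound realizations of the placements of $\Sigma_0$. By Lemma~\ref{lem:factor} and \eqref{eq:cheap}, the matrix $\theta^j(F_\Sigma-L_{\Sigma_1}Q_{\Sigma_0}L_{\Sigma_2}^\top)$ is cheap. We have $\|Q_{\Sigma_0}\|\le p^sn^{o(1)}$ w.o.p., and $j\ge|\Sigma_1|+|\Sigma_2|-s$. Therefore
\[
\theta^j\,|v^\top L_{\Sigma_1}Q_{\Sigma_0}L_{\Sigma_2}^\top v|\le n^{o(1)}\sum_{i=1,2}\theta^{2|\Sigma_i|-s}p^s\|L_{\Sigma_i}^\top v\|^2 .
\]
By Lemma~\ref{lem:left}, $\theta^jF$ is cheap.

We have shown that $\omega_j\le\omega_*+\epsilon j$ for every $j$, that is, $\omega'\le\omega_*$. Since $\omega'$ is finite, this means $\omega'\le\max\{0,\omega_D-\frac12\}$. Then $\omega_D\le\omega'+\frac14\le\max\{\frac14,\omega_D-\frac14\}$, so $\omega_D\le\frac14$.
\end{proof}

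\subsection{The Upper Bound}\label{sec:upper}
We prove Theorem~\ref{thm:formal}(b). The eigenvalue bound gives $\sos_d\le\sos_2\le C\sqrt n$ w.o.p., so we may assume that $d$ is large. Let $h$ be the least even integer with $2^h\ge d$, and put $m_0=d-h\ge r$.

\paragraph{Templates.}
For $m_0\le m\le d$ we build a graph $\cT_m$ with $m$ ordered roots, two of which are \emph{special}. Its other vertices are \emph{internal}, and each edge is \emph{forced} or \emph{free}. The graph $\cT_{m_0}$ consists of isolated roots.

Given $\cT_m$, let $j=\lfloor(m-1)/2\rfloor$. Split its roots into $I=(u_0,\dots,u_j)$, $W=(w_1,\dots,w_j)$ and a set $Z$ of at most one root, so that $u_0$ and $w_1$ are the special roots. Join each $w_i$ to all of $I$, by forced edges to $u_0$ and $u_i$ and by free edges otherwise. Take two copies of the result, identify them along $X=W\cup Z$, and join all pairs in $X$ by free edges. This is $\cT_{m+1}$. Its roots are $I$, the copy $I'$ and $Z$, and its special roots are $u_0$ and $u_0'$.

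By induction, every internal vertex is joined to both special roots by forced paths through internal vertices. Each step makes $j$ roots internal and adds at least $j(5m/4-4)$ free edges. Let $v_m$ be the number of vertices of $\cT_m$, put $v=v_d$, and let $f$ be the number of free edges of $\cT_d$. Then $v_{m+1}=2v_m-|X|$, and
\begin{equation}\label{eq:size}
cd^2\le v\le Cd^2,\qquad f\ge(v-d)(5m_0/4-4).
\end{equation}

Give a forced edge the value $\chi_e$ and a free edge the value $(1+\chi_e)/2$. For an $m$-tuple $S$, let $\Phi_m(S)$ be the sum, over injective embeddings of $\cT_m$ with roots at $S$, of the product of the edge values. In $\cT_d$ the roots form two $r$-tuples $I,I'$. Let $\Phi$ be the matrix with entries $\Phi_d(I,I')\prod_i\chi_{u_iu_i'}$. Lemma~\ref{lem:template} shows that w.o.p.
\begin{equation}\label{eq:Phi}
\|\Phi\|\le2\cdot6^v\,v^{(v+r)/2}\,2^{-f/2}\,n^{(v-r)/2}.
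\end{equation}

\paragraph{Moments of the clique size.}
In this subsection let $\mu$ be any feasible point. Let $\pE$ be the associated linear functional on polynomials of degree at most $d$ modulo $x_i^2=x_i$, so that $\pE\,x_S=\mu(S)$. Put $\bar x=\sum_ix_i$ and $k=(\pE\,\bar x^{m_0})^{1/m_0}$.

For $i\le m_0$, the univariate polynomials $\frac i{m_0}t^{m_0}+1-\frac i{m_0}\pm t^i$ are nonnegative, and hence sums of squares. This gives $|\pE\,\bar x^i|\le k^i$. In particular the objective is at most $k$, so we may assume $k\ge2^{-d}\sqrt n$. The sum of $\mu$ over $i$-tuples of distinct vertices is $\pE\,\bar x(\bar x-1)\cdots(\bar x-i+1)$. It is at most $(1+o(1))k^i$, with asymptotic equality for $i=m_0$.

\paragraph{Repeated Cauchy--Schwarz.}
Let $A_m=\sum_S\Phi_m(S)\mu(S)$. We claim that $A_m\ge(1-o(1))k^{v_m}$, which we have just seen for $m=m_0$. Let $B(I,X)$ be $\Phi_m(I,X)$ times the values of the new edges between $I$ and $W$. These values equal $1$ on cliques, so
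\[
A_m^2=\Big(\sum_{X\text{ clique}}\pE\Big[x_X\sum_IB(I,X)\,x_{I\cup Z}\Big]\Big)^2\le(1+o(1))\,k^{|X|}\sum_{X\text{ clique}}\pE\Big(\sum_IB(I,X)\,x_{I\cup Z}\Big)^2 .
\]
The degrees are allowed because $|X|\le|I\cup Z|\le r$. In the last sum, the pairs of embeddings that share only $X$ contribute exactly $A_{m+1}$.

For the other pairs, expand $B$ into ribbons $(I\cup Z,X,\cdot)$. These ribbons are left: $W$ is the unique minimum vertex cover of the forced edges between $I$ and $W$, and all internal vertices are joined to $u_0$. By Lemma~\ref{lem:overlap}, each overlap pattern has positive excess. After summing over its absent vertices, it contributes $O(p^{-v_{m+1}}n^{-1/2})$ times $\langle F,M_\mu\rangle$. Here $F$ sums $p^{|V(\rho)|}\chi_\rho$ over the copies of a fixed ribbon $\rho$ with $i=|I\cup Z|$ roots on each side.

Edges between roots do not change $\langle F,M_\mu\rangle$, so we may add a matching that makes $\rho$ a middle ribbon. Lemma~\ref{lem:norm} and the bound on the trace of the relevant block of $M_\mu$ give $|\langle F,M_\mu\rangle|\le(pk)^in^{o(1)}$. This holds on an event that does not depend on $\mu$. Since $pk=\Omega(1)$ and $i\le v_{m+1}$, the overlaps contribute $o(k^{v_{m+1}})$. The claim follows.

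Finally, $A_d\le(1+o(1))k^r\|\Phi\|$. With \eqref{eq:size} and \eqref{eq:Phi}, and with $C$ changing between occurrences, this gives
\[
\frac k{\sqrt n}\le C\sqrt v\;2^{-f/(2(v-r))}\le Cd\,2^{-5m_0/8}\le C\,d^{13/8}2^{-5d/8}.
\]

\subsection{Proof of Main Theorem}
\begin{proof}[Proof of Theorem~\ref{thm:formal}]
Part (b) was proved above, and part (c) is Lemma~\ref{lem:count}. For part (a), fix $\xi$ and take $K_0$ large. By Fact~\ref{fact:canon} and Lemmas~\ref{lem:narrow} and~\ref{lem:overlap}, the matrix $LQL^\top-M_\mu$ has two kinds of terms.

The first kind are narrow ribbons with between $T$ and $3T$ vertices. By Lemma~\ref{lem:norm} with parameter $\zeta p$, their sum has norm at most $\zeta^{-T}n^{o(1)}$. It therefore costs $o(1)$, by \eqref{eq:trivial}. The second kind form a definable family of configurations of positive excess. By Lemma~\ref{lem:fold}, Theorem~\ref{thm:cost} and \eqref{eq:trivial}, their sum costs at most $n^{-1/4+o(1)}$.

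So a positive $\nu$ with $\nu(\emptyset)=o(1)$ dominates $LQL^\top-M_\mu$. By Theorem~\ref{thm:Q}, with probability $1-O(n^{-\xi})$ the functional $(\mu+\nu)/(1+\nu(\emptyset))$ is positive. It has value $1$ at $\emptyset$, and the $2\times2$ minors of its moment matrix show that all its values are at most $1$.

Lemma~\ref{lem:norm} with $s=0$ gives $|\sum_i\mu(\{i\})-np|\le n^{o(1)}$. Since $\nu\ge0$, the objective is at least $(\lambda-o(1))\sqrt n$. As $\xi$ was arbitrary, this proves (a).
\end{proof}

\section{Concentration of Ribbon Sums}\label{sec:conc}

We use one counting estimate. Fix a set of $m+x=O(\log n)$ vertices. Consider the $K$-tuples of graphs of branchwidth at most $d$ on this set in which each of the first $m$ vertices lies in at most one graph. Since $b_d(m)=O(m!\,\lambda^{-2m})$, their number is at most
\begin{equation}\label{eq:count}
\sum_{m_1+\dots+m_K=m}\frac{m!}{m_1!\cdots m_K!}\prod_ib_d(m_i+x)\le m!\,\lambda^{-2m}(\log n)^{O(x+1)} .
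\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Restrict $\cK_s$ to the nonzero terms with $|Y|=u$, $|X|=x$ and $|Y'|=u'$. Let $j$ and $j'$ be the numbers of components of the graphs induced by $\alpha$ on $Y$ and by $\beta$ on $Y'$. Fix an integer $t$. By Cauchy--Schwarz, the restricted matrix has norm at most
\[
p^{u+x+u'}\Big(\max_b\sum\mult(H_L)^2\,t^{j-j'}\Big)^{1/2}\Big(\max_a\sum\mult(H_R)^2\,t^{j'-j}\Big)^{1/2},
\]
where the sums run over the terms in column $b$ and in row $a$, respectively.

Fix $b$. There are $(\log n)^{O(x)}$ choices of $X$. The set $Y'$ is a union of $j'$ components of $b$ with $X$ deleted, so $\sum_{Y'}t^{-j'}\le(1+1/t)^{K\log n}\le n^{K/t}$. The edges of $H_R$ meeting $Y'$ are those of $\beta$, and by \eqref{eq:count} its edges inside $X$ have $(\log n)^{O(x+1)}$ choices. There are at most $n^u/u!$ choices of $Y$.

The sum of $\mult(H_L)^2t^j$ over $H_L$ counts graphs with two thin colourings and a $t$-colouring of the components on $Y$. Their common refinement has $K^2t$ colours, and at most $x+2K$ vertices see more than one. By \eqref{eq:count}, this sum is at most $u!\,\lambda^{-2u}(\log n)^{O(x+1)}$. Finally, the root set of $a$ has $(\log n)^{O(1)}$ choices.

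The first maximum is thus at most $p^{-2u}n^{K/t}(\log n)^{O(x+1)}$, and the second is bounded symmetrically. The restricted matrix has norm at most $p^xn^{K/t}(\log n)^{O(x+1)}$. Sum over $u,u'$ and $x\ge s$, and note that $t$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:norm}]
Split each ribbon at its pinned set, which has size at least $s$. A thin colouring restricts to thin colourings of the two sides. So on states with $O(\log n)$ vertices, multiplication by $F$ is dominated entrywise by $(\log n)^{O(1)}\cK_s$. For fixed $k$, computing $(FF^\top)^ke_I$ visits only such states. Hence $\E\|(FF^\top)^k\|_F^2\le O(n^d)(p^sn^{o(1)})^{4k}$. Apply Markov's inequality with $k$ large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fold}]
Regard the roots as marked. Call an unmarked vertex \emph{single} if it lies in exactly one $H_i$, and a \emph{ghost} if it is absent and lies in exactly two. Call all other vertices \emph{exceptional}. Single vertices and ghosts contribute $0$ to the excess, and each unmarked exceptional vertex contributes at least $1$. So there are at most $g+O(1)$ exceptional vertices.

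An edge at a ghost lies in two of the $H_i$, so it does not end at a single vertex. The \emph{ghost part}, formed by the edges meeting ghosts, is therefore attached to the rest only at exceptional vertices. It is a union of subgraphs of the $H_i\cap H_{i'}$, and each ghost lies in just one of these. Give a ghost part with $m$ ghosts the weight $p^{2m}$. By \eqref{eq:count}, the total weight of all ghost parts attached to given exceptional vertices is at most $(\log n)^{O(g+1)}$.

Fix $g$. Colour each visible edge by the first $H_i$ containing it. This colouring is thin, for a larger $K$. Apart from its ghost part, the configuration is determined by the coloured visible ribbon $\rho$, the exceptional vertices, and boundedly many data about them. Each absent exceptional vertex has at most $n$ positions and carries a factor $p^2$. So the total coefficient of $\rho$ is at most $p^{|V(\rho)|+g}(\log n)^{O(1)}$.

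Since censuses determine the census of a union, the sum over ghost parts depends only on the census of the rest with the exceptional vertices marked. The sum over these marks then depends only on a higher census of $\rho$. Hence $n^{g/2}F_g$ is tame.

For unbounded $g$, the same count bounds the coefficient of an uncoloured ribbon $\rho$ by $p^{|V(\rho)|+g}n^{O(1)}(\log n)^{O(g)}$, where $n^{O(1)}$ accounts for the colours of the single vertices. By \eqref{eq:count}, the ribbons that occur satisfy $\sum_\rho p^{2|V(\rho)|}\le(\log n)^{O(g+1)}$. Thus $\E\|F_g\|_F^2\le n^{O(1)-g}(\log n)^{O(g)}$, with constants independent of $g$. Given $\xi$, Markov's inequality handles all excesses above a large constant, and Lemma~\ref{lem:norm} handles the others.
\end{proof}

\begin{lemma}\label{lem:template}
The matrix $\Phi$ of Section~\ref{sec:upper} satisfies \eqref{eq:Phi} w.o.p.
\end{lemma}
\begin{proof}
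The matrix $2^f\Phi$ is a sum of characters, one for each embedding and each subset of the free edges. Consider multiplication by it on states with $O(\log n)$ vertices, now with ordered roots. Split the terms into at most $3^v$ classes according to which template vertices land in $Y$, in the pinned set $X$, and in $Y'$. The norm of a class is at most the geometric mean of its largest row sum and its largest column sum.

The matching $u_iu_i'$ forces $|X|\ge r$. A class with $|X|>r$ has norm at most $n^{(v-r-1)/2}(\log n)^{O(1)}$.

If $|X|=r$, then $X$ consists of one end of each matching edge. It misses one special root, to which all internal vertices are joined. So every vertex of $Y'$ is joined to $I'$ within $Y'$, and every vertex of $X$ lies in $I'$ or is adjacent to $Y'$. Given $b=(I',\beta)$, we can thus find $X\cup Y'$ by exploring $\beta$ from $I'$. At each vertex we decide whether it is in $Y'$, and we continue from it if it is. This gives at most $2^v$ sets, each with at most $(|Y'|+r)!$ placements of the template vertices.

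The free edges meeting $Y'$ are then determined by $\beta$, and there are none inside $X$. It remains to place $Y$ and to choose the free edges that meet $Y$ but not $Y'$. Rows are counted symmetrically, so the product of the largest row and column sums is at most $4^vv^{v+r}2^fn^{v-r}$.

On these states, multiplication by $\Phi$ therefore has norm at most $(1+o(1))6^vv^{(v+r)/2}2^{-f/2}n^{(v-r)/2}$. Each multiplication adds at most $v$ vertices. We may therefore argue as in the proof of Lemma~\ref{lem:norm} with $k$ a large multiple of $\log n$, which loses less than a factor of $2$.
\end{proof}

\appendix
\section{Facts about Branchwidth}\label{app}

\begin{lemma}\label{lem:count}
We have $\gamma_d\le C\,2^{5d/4}/d$ and $\gamma_4<21^2$.
\end{lemma}
\begin{proof}
Fix $d$ roots $S$ and a disjoint set $U$ of $m$ vertices. Let $a_m$ count the graphs $H$ on $S\cup U$ that have no edge inside $S$ and such that $(H,S)$ has width at most $d$. Let $a_m'$ count those in which $U$ is nonempty and connected. Then $b_d(m)\le a_m$, and the exponential generating functions satisfy $A(x)\le\exp A_1(x)$ coefficientwise, where $A_1$ is that of $(a_m')$.

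For a graph counted by $a_m'$, take the first split $H=H_1\cup H_2$. The set $W=V(H_1)\cap V(H_2)\cap U$ is nonempty, by connectivity. If $H$ has at most one edge, take $W=U$ and $H_2=\emptyset$ instead. Put $w=|W|$, and enlarge $W\cup(S\cap V(H_i))$ to a $d$-subset $S_i$ of $S\cup W$. There are $\binom dw^2$ possible pairs $(S_1,S_2)$. The number of possible edges inside $S_1$ or $S_2$ is at most
\[
w\min\{d,2d-2w\}+w^2/2\le w\big(5d/4-|w-d/2|/2\big).
\]
The remaining edges of $H_i$ form a graph counted by $A$, with root set $S_i$. So $A_1\le BA^2$ coefficientwise, where
\[
B(x)=\sum_{w=1}^d\binom dw^2\,2^{w(5d/4-|w-d/2|/2)}\,\frac{x^w}{w!}.
\]
At $x=cd\,2^{-5d/4}$, the $w$th term is at most $(1024ec)^w$ if $w\ge d/4$, and at most $(cd^32^{-d/8})^w$ otherwise. Hence $B(x)\le\frac18$ for a small absolute $c$. Since $B(0)=0$ and $e^{4/8}<2$, induction on the degree shows that every partial sum of $A(x)$ is at most $2$. Thus $\gamma_d\le1/x$.

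Graphs of branchwidth at most $4$ have treewidth at most $5$ \cite{GMX}. Labelled graphs of treewidth at most $t$ have growth constant at most $et2^t$ (see \cite{BNS}). So $\gamma_4\le160e<21^2$.
\end{proof}

\begin{lemma}
Branchwidth at most $d$ and narrowness are MSO properties.
\end{lemma}
\begin{proof}
Branchwidth at most $d$ is closed under minors. It is therefore defined by finitely many excluded minors \cite{GMXX}, and so by an MSO sentence.

For $1\le|S|\le d$, add to $H$ a set of $3d+1$ stars with new centres and leaf set $S$. We claim that the result has branchwidth at most $d$ exactly when $(H,S)$ has width at most $d$. If $(H,S)$ has width at most $d$, split off the stars one at a time and halve each of them repeatedly.

Conversely, some part of a decomposition contains between one third and two thirds of the star edges. At most $d$ centres lie on its boundary, so both it and its complement contain a whole star. Re-root the decomposition at this split. Then every vertex of $S$ that is met by a proper part lies on the boundary of that part, and restricting to $H$ proves the claim.

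By the Feferman--Vaught theorem, having width at most $d$ is thus determined by the type of $(H,S)$. The condition on components is MSO as well.
\end{proof}

\end{document}
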